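\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mct}{\mathcal{M}^{\mathrm{ct}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pair}[1]{\bigl\langle #1\bigr\rangle}

\begin{document}

\title{The dimension of the universal Brill-Noether variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The variety of pairs consisting of a curve of genus $g$ and a line bundle of degree $d\leq g-1$ with at least $r+1$ sections has expected dimension $3g-3+\rho$. It also contains a hyperelliptic locus of dimension $2g-1+d-2r$. We show that for $r\geq 19$ its dimension is the larger of these two numbers, however negative the Brill-Noether number $\rho$ may be. For $r\geq 5$ the same holds with an error of at most one. The proof rests on a splitting theorem for arbitrary subvarieties of codimension at most $g-6$ in the moduli space of two-pointed curves.
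\end{abstract}

\maketitle

For a smooth complex curve $C$ of genus $g$, let $W^r_d(C)\subset \Pic^d(C)$ be the locus of line bundles with at least $r+1$ independent sections. As $C$ varies in $\M_g$, these loci form the {\it universal Brill-Noether variety} $\W^r_{g,d}$. By Serre duality and Clifford's theorem, the range of interest is $0<2r\leq d\leq g-1$. Every component of $\W^r_{g,d}$ has dimension at least $3g-3+\rho$, where
\[
\rho:=g-(r+1)(g-d+r).
\]
A component of larger dimension is called {\it superabundant}.

Two classical results describe the fibres of $\W^r_{g,d}\to\M_g$ at opposite ends of the moduli space. For a general curve, $W^r_d(C)$ has dimension $\rho$, and is empty when $\rho<0$ \cite{GH}. For an arbitrary curve, Martens' theorem gives $\dim W^r_d(C)\leq d-2r$, with equality exactly for hyperelliptic curves \cite[IV.5]{ACGH}. The hyperelliptic curves therefore contribute a locus of dimension $2g-1+d-2r$.

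\vskip 4pt

Much less is known between these extremes. Families of pencils and of birational nets have the expected dimension \cite[Ch.~XXI]{ACG}. For arbitrary $r$, Eisenbud and Harris \cite{EH89} and Edidin \cite{Ed} bounded the codimension of the image of $\W^r_{g,d}$ in $\M_g$, obtaining the expected answer for $-3\leq\rho<0$ (with $g\geq 12$ when $\rho=-3$). Pflueger \cite{Pf} constructed components of the expected dimension for $\rho\geq -g+3$. Harris \cite{Ha} conjectured that superabundant components of the Hilbert scheme occur only in a codimension in $\M_g$ growing linearly with $g$. For examples and recent accounts, see \cite{BF, Keem, Vo}. Our main result determines the dimension of $\W^r_{g,d}$ with no hypothesis on $\rho$.

\begin{thm}
\label{main}
Let $2r\leq d\leq g-1$. If $r\geq 19$, then
\[
\dim \W^r_{g,d}=\max\{3g-3+\rho,\ 2g-1+d-2r\}.
\]
More precisely, for $r\geq 4$ every superabundant component of $\W^r_{g,d}$ has dimension at most $2g-1+d-2r+\epsilon$, where $\epsilon=0$ for $r\geq 19$, $\epsilon=1$ for $5\leq r\leq 18$, and $\epsilon=2$ for $r=4$.
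\end{thm}

For instance, take $d=g-1$ and $r\geq 19$. The points of multiplicity at least $r+1$ on theta divisors of Jacobians form a family of dimension $4g-3-(r+1)^2$ when $r^2\leq g-2$, and of dimension $3g-2-2r$ otherwise.

For $r=1,2$ the formula follows from the results on pencils and nets quoted above. We expect it to hold for all $r$, but we have neither treated $r=3$ nor removed $\epsilon$ for $4\leq r\leq 18$.

\vskip 4pt

In \S\ref{bound} we deduce Theorem \ref{main} from a statement on arbitrary subvarieties of $\M_{g,2}$. That statement is proven in \S\ref{split}, using positivity results established in \S\ref{pos}. In \S\ref{appl} we determine, up to one value of $\rho$, when $\W^r_{g,d}$ is pure of the expected dimension, and we derive the linear bound predicted by Harris.

\vskip 4pt

The use of flag curves and limit linear series goes back to Eisenbud and Harris. In codimension one and two, degenerations are found by means of divisor classes and test families, as in \cite{EH89, FT}. In higher codimension, a family may meet a boundary divisor only inside deeper strata, and all of its conditions may stay on one side of the node. We overcome the first difficulty by computing an intersection number in two orders. The test classes are built from the Hodge classes used by Faber and Pandharipande \cite{FP}, and the resulting chains of curves are in the spirit of Looijenga's argument \cite{Lo}. We overcome the second by an obstruction coming from projective connections, which is related to Keel's proof that cotangent classes fail to be semiample in characteristic zero \cite{Ke}.

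\section{Bounding families of linear series}
\label{bound}

Subvarieties are closed and irreducible. Let $X\subset\M_{g,2}$ be a subvariety of codimension $c$, and let $\Xb$ be its closure in the space $\Mct_{g,2}$ of curves $(C,x_1,x_2)$ of compact type. We call $J:=g-c$ the {\it surplus} of $X$, and set
\[
u(c,J):=\min\bigl\{c,\ \max\{1,\lfloor J/3\rfloor\}\bigr\}.
\]
A curve in $\Mct_{g,2}$ is a {\it flag curve} if all components on the path from $x_1$ to $x_2$ are rational. The maximal connected subcurves attached to this path are its {\it tails}; they may be reducible. A {\it splitting of type} $(c_1,J_1;c_2,J_2)$, where $c_1+c_2=c$ and $J_1+J_2=J$, is a component of
\[
\Xb\cap(\M_{g_1,2}\times\M_{g_2,2}),\qquad g_i=c_i+J_i,
\]
whose two projections have codimension at most $c_1$ and $c_2$. Here the product parametrizes unions of two {\it smooth} curves meeting at a node, with $x_1$ on the first and $x_2$ on the second.

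\begin{thm}
\label{top}
Let $X\subset\M_{g,2}$ have codimension $c$ and surplus $J\geq 2$.
\begin{enumerate}
\item[(i)] The monodromy group of $X$ on $H^1(C,\mathbb{C})$ is Zariski dense in $\mathrm{Sp}_{2g}$.
\item[(ii)] $\Xb$ contains a flag curve with at least $J$ tails.
\item[(iii)] If $c\geq 1$ and $J\geq 6$, then $X$ has a splitting with $J_1,J_2\geq 2$ and $u(c_1,J_1)+u(c_2,J_2)\geq u(c,J)$.
\end{enumerate}
\end{thm}

We assume Theorem \ref{top} for the rest of this section. For an index $\alpha:0\leq\alpha_0\leq\cdots\leq\alpha_r$, let $\sigma_\alpha$ be the Schubert class on the Grassmannian $G(r+1,d+1)$, taken to be zero if $\alpha_r>d-r$. For $0\leq s\leq a$ define the index $\tau(a,s)$ by
\[
\tau(a,s)_j:=a-(s-j)_+,\qquad j=0,\dots,r,
\]
where $(x)_+=\max\{x,0\}$.

\begin{prop}
\label{schubert}
Let $X\subset\M_{g,2}$ have codimension $c$ and surplus $J\geq 2$. There are positive integers $a_1,\dots,a_N$ with
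\[
\sum a_i=g,\qquad N\geq J,\qquad \sum\min\{a_i,2\}\geq J+u(c,J),
\]
having the following property for all $r,d,\alpha,\beta$ and all $0\leq s_i\leq a_i$. Suppose that for general $(C,x_1,x_2)\in X$, the line bundles carrying a $\mathfrak{g}^r_d$ with ramification at least $\alpha$ at $x_1$ and at least $\beta$ at $x_2$ form a non-empty set of codimension at most $\sum s_i$ in $\Pic^d(C)$. Then
\[
\sigma_\alpha\,\sigma_\beta\prod_i\sigma_{\tau(a_i,s_i)}\neq 0.
\]
\end{prop}

\begin{proof}
We begin with two observations. Put $s=\sum s_i$. Over a finite cover of an open subset of $X$, choose a flat family of subvarieties of codimension $s$ inside the given loci. By Theorem \ref{top}(i), their class is a positive multiple of $\theta^s$. Specialize to a curve in $\Xb$ with components $C_v$ of genera $g_v$, and choose $0\leq s_v\leq g_v$ with sum $s$. The limit cycle pairs positively with $\prod\theta_v^{g_v-s_v}$. Hence it has a component
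\[
\Gamma\subset\prod\Pic^d(C_v)
\]
whose projections have codimension at most $s_v$. Every point of $\Gamma$ underlies a possibly crude limit $\mathfrak{g}^r_d$ with the given ramification \cite{EH86}.

Next, let $\gamma$ and $\gamma^\vee$ be Poincar\'e dual indices, and let $\Pi_1,\Pi_2$ be products of Schubert classes. Then
\begin{equation}
\label{glue}
\Pi_1\sigma_\gamma\neq 0\ \text{ and }\ \sigma_{\gamma^\vee}\Pi_2\neq 0\quad\Longrightarrow\quad\Pi_1\Pi_2\neq 0.
\end{equation}
Indeed, $\Pi_2$ contains some $\sigma_\nu$ with $\nu\leq\gamma$, and $\Pi_1\sigma_\nu\neq 0$.

We now use induction on $J$. Suppose that $c=0$ or $J\leq 5$. Let the $a_i$ be the genera of the tails of the flag curve in Theorem \ref{top}(ii). If $c\geq 1$, then $N>J$ or some $a_i\geq 2$, so the numerical conditions hold. Choose the $s_v$ to have sum $s_i$ on the $i$-th tail, and take a very general point of $\Gamma$. By Lemma \ref{tail} below, the $i$-th tail imposes ramification at least $\tau(a_i,s_i)$ on the rational component that carries it. On $\mathbb{P}^1$, Schubert conditions at distinct points intersect in the expected dimension \cite{EH83}. Thus on each rational component of the path the product of the relevant Schubert classes is non-zero, and we conclude by (\ref{glue}).

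Otherwise, take the splitting of Theorem \ref{top}(iii), and let $X_1,X_2$ be the closures of its projections. Apply the inductive hypothesis to subvarieties of $X_1,X_2$ of codimension exactly $c_1,c_2$ in the two moduli spaces, and concatenate the two lists $(a_i)$. Construct $\Gamma$ at a very general point of the splitting, dividing $s$ according to the two lists. On a dense subset of $\Gamma$ the two aspects have ramification at least $\gamma$ and $\gamma^\vee$ at the node, for a fixed $\gamma$. So the hypothesis of the proposition holds on $X_1$ for $(\alpha,\gamma)$ and on $X_2$ for $(\gamma^\vee,\beta)$. It passes to subvarieties by semicontinuity, and we conclude by induction and (\ref{glue}).
\end{proof}

Let $\W$ be a component of $\W^r_{g,d}$, with $0<2r\leq d\leq g-1$. Let $c$ be the codimension of its image in $\M_g$ and $f$ the dimension of its general fibre. Set
\[
J=g-c,\qquad t=c-f,\qquad n=r+1,\qquad n'=g-d+r\geq n.
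\]
Then $\dim\W=3g-3-t$. Hence $nn'\geq g+t$, with strict inequality exactly when $\W$ is superabundant.

Suppose that $J\geq 2$, and apply Proposition \ref{schubert} to the preimage in $\M_{g,2}$ of the image of $\W$, with $\alpha=\beta=0$. We find that $\prod\sigma_{\tau(a_i,s_i)}\neq 0$ whenever $\sum s_i=g-f=J+t$.

The representation of $\mathrm{GL}_n$ attached to $\tau(a,s)$ is $\det^a\otimes (S_{\delta(s)})^\vee$, where $\delta(s)$ consists of the first $n$ rows of the staircase $(s,s-1,\dots,1)$. Since $\sum a_i=g$, the non-vanishing says that $\bigotimes S_{\delta(s_i)}$ contains some $S_\mu$ with $\mu_n\geq g-(d-r)=n'$. By the Littlewood-Richardson rule, the number of boxes of $\mu$ in the first $n'$ columns is at most the sum of the corresponding numbers for the $\delta(s_i)$. Therefore
\begin{equation}
\label{boxes}
nn'\leq\sum_i\Phi(s_i),\qquad \Phi(s):=\sum_{l=1}^s\varphi(l),\qquad\varphi(l):=\bigl(\min\{l,\,n,\,n+n'-l\}\bigr)_+.
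\end{equation}
Write $\sum\min\{a_i,2\}=J+u^*$, so that $u^*\geq u(c,J)$. If $t\leq u^*$, we can take all $s_i\leq 2$, and since $N\geq J$, at most $t_+$ of them need to equal $2$. As $\Phi(1)=1$ and $\Phi(2)=3$, we obtain
\begin{equation}
\label{small}
t\leq u^*\quad\Longrightarrow\quad nn'\leq J+t+t_+\leq g+t.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound for $\dim\W^r_{g,d}$ is clear. Suppose that $\W$ is superabundant and that $\dim\W>2g-1+d-2r+\epsilon$, that is,
\[
t\leq n+n'-4-\epsilon.
\]
Martens' bound $f\leq d-2r$ gives $J\geq 3$. By (\ref{small}), we have $u^*<t\leq c$. Hence $u:=u(c,J)$ satisfies $u\geq 1$ and $J\leq 3u+2$.

Put $k=t-u^*$, so that $1\leq k\leq n+n'-5$. Choose $\min\{a_i,2\}\leq s_i\leq a_i$ with sum $J+t$; then $\sum(s_i-2)_+=k$. If $s_i\geq s_j\geq 3$, then $n+n'-(s_i+1)\geq s_j$, and so $\varphi(s_i+1)\geq\varphi(s_j)$. Thus the right-hand side of (\ref{boxes}) does not decrease if all $k$ extra units are moved to a single term. At most $u^*$ of the $a_i$ exceed $1$, so
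\[
nn'\leq\Phi(k+2)-3+J+2u^*.
\]
By the symmetry $\varphi(l)=\varphi(n+n'-l)$, we have $nn'-\Phi(k+2)=\Phi(n+n'-3-k)$, and
\[
u^*+1+\epsilon\leq n+n'-3-k\leq n+n'-4.
\]
Set $e=u+1+\epsilon$. Since $\varphi(l)\geq 2$ for $2\leq l\leq n+n'-4$, it follows that $\Phi(e)\leq J+2u-3\leq 5u-1$. Equivalently,
\begin{equation}
\label{contra}
\sum_{l=1}^{e}\bigl(\varphi(l)-5\bigr)\leq-6-5\epsilon,\qquad\text{with } e\leq n+n'-4.
\end{equation}
For $n\geq 5$, the terms with $l\leq 4$ contribute at least $-10$. All others are non-negative, except for a term $-1$ at $l=n+n'-4$. So the sum is at least $-11$, which settles $r=4$. For $n\geq 6$, the exceptional term is preceded by $\varphi(6)-5=1$. So the sum is at least $-10$, which settles $5\leq r\leq 18$.

Now let $r\geq 19$. It suffices to prove that $J\geq r+2$. Indeed, then $u\geq 7$, the terms $l=6,7,8$ contribute $6$, and the sum in (\ref{contra}) is at least $-5$.

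Let $(C,L)\in\W$ be general. Then $h^0(L)=r+1$ by \cite[IV.3.5]{ACGH}. Suppose that the moving part $L_0$ of $L$ maps $C$ with degree $m\geq 2$ onto a curve of geometric genus $\gamma$ and degree $d'\geq r$. Counting branch points, line bundles and base points gives
\begin{align*}
\dim\W&\leq(2g+2m-5)+(d-mr)&&\text{if }\gamma=0,\\
\dim\W&\leq(2g-2)+(d'-r)+(d-md')&&\text{if }\gamma\geq 1.
\end{align*}
Both bounds are at most $2g-1+d-2r$. Hence $|L_0|$ is birational.

We use the argument of Accola, Griffiths and Harris. The sections of $L_0$ vanishing at $r-1$ general points form a pencil with no other base points. By the base point free pencil trick, the Petri map of $L_0$ has rank at least $2h^1(L_0)-h^1(L_0^2)+r-1$. So $L_0$ moves on $C$ in dimension at most $h^0(L_0^2)-3r\leq\deg L_0+1-3r$. It follows that $f\leq d+1-3r$. Together with $2g-3+J+f\geq 2g+d-2r$, this gives $J\geq r+2$.
\end{proof}

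It remains to prove the form of Martens' theorem used in Proposition \ref{schubert}.

\begin{lem}
\label{tail}
Let $(T,q)$ be a pointed curve of compact type and genus $a$, with components $C_v$. Consider a limit $\mathfrak{g}^r_d$ on $T$ whose line bundle $L_v$ on each $C_v$ is very general in a subvariety of codimension at most $s_v$ of $\Pic^d(C_v)$. If $b_0<\cdots<b_r$ are its vanishing orders at $q$ and $s=\sum s_v$, then
\[
d-b_{r-j}-j\geq a-(s-j)_+\qquad\text{for } j=0,\dots,r.
\]
\end{lem}

\begin{proof}
Suppose that a twist of $L_v$ by nodes and marked points has degree $e$ and at least $i+1$ sections. Either $e-i\geq g_v$, or $g_v-s_v\leq\dim W^i_e(C_v)\leq e-2i$ by Martens' theorem and Serre duality. In both cases
\begin{equation}
\label{martens}
e-i\geq g_v-(s_v-i)_+.
\end{equation}
Let $C_v$ contain $q$. Let the branches attached to $C_v$ have genera $a^{(k)}$, and let $s^{(k)}$ be the corresponding partial sums of $s$. Write $j=i+\sum j_k$ with non-negative terms such that
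\[
(s_v-i)_++\sum(s^{(k)}-j_k)_+=(s-j)_+.
\]
By induction on the number of components, vanishing to order $j_k+a^{(k)}-(s^{(k)}-j_k)_+$ at the $k$-th node imposes at most $j_k$ conditions on the $C_v$-aspect. Impose all these conditions on the $j+1$ sections vanishing to order $b_{r-j}$ at $q$, and apply (\ref{martens}).
\end{proof}

\section{Splitting families of pointed curves}
\label{split}

In this section we prove parts (ii) and (iii) of Theorem \ref{top}. Chow groups have rational coefficients. Consider $\Mct_{g,2}$, or a product of such spaces of total genus $g$. The top Hodge class $\lambda_g$ vanishes on the locus of curves with a non-separating node. Hence for a cycle $V$ of dimension $g$, the number
\[
\pair{V}:=\deg\bigl(\lambda_g\cdot\text{(closure of $V$ among stable curves)}\bigr)
\]
depends only on the class of $V$.

For $0<i<g$, let $\Delta_i=\Mct_{i,2}\times\Mct_{g-i,2}$ be the boundary divisor on which $x_1$ lies on the left half, of genus $i$, and $x_2$ on the right half. Its class is $\delta_i$, and its normal bundle has class $-(\psi_2\otimes 1+1\otimes\psi_1)$.

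Let $\theta$ be the pull-back, under the section $x_1-x_2$ of the universal Jacobian, of the symmetric theta class trivialized along the zero section. It restricts to $\theta\otimes 1+1\otimes\theta$ on $\Delta_i$. The class $\theta^g/g!$ is the pull-back of the zero section, $\theta^{g+1}=0$, and $2\theta=\psi_1+\psi_2-\sum\delta_i$; see \cite{Hain, GZ}. Thus
\begin{equation}
\label{rel}
(\psi_1+\psi_2)\,\theta^g=\sum_{0<i<g}\delta_i\,\theta^g.
\end{equation}

We write $A$ for an ample class on the stable compactification of any factor. A {\it monomial} is a product of classes $A,\psi_k,\theta,\lambda_k$ from the factors. Let $V$ be a subvariety and $\mu$ a monomial of degree $\dim V-g$. We use the following facts.

\begin{enumerate}
\item[(a)] $\pair{V\cdot\mu}\geq 0$. Indeed, the Hodge bundle and the $\psi_k$ are nef, so \cite{FL} applies to them. Moreover, the theta class plus a large multiple $mA$ is ample on the Jacobian. Pulling back by $N(x_1-x_2)$ shows that $\theta+mN^{-2}A$ is semiample on $\Mct_{g,2}$ for all $N$.

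\item[(b)] If $\pair{V\cdot\mu}>0$, it stays positive when $\psi_k$, $\theta$ or $\lambda_k$ is replaced by the power of $A$ of the same degree from the same factor. This holds because $mA$ minus any given divisor is ample for large $m$, and $\lambda_1^k-\lambda_k$ is a non-negative combination of Schur polynomials.

Conversely, if the general curve in that factor is smooth, $A$ may be replaced by $\psi_k$. Indeed, $\psi_k$ is nef and big with exceptional locus in the boundary \cite[Theorem 0.4]{Ke}. By \cite{Na}, it is the sum of an ample class and an effective divisor not containing $V$.

\item[(c)] If $\pair{V\cdot\mu}>0$ and $\mu$ contains $\theta^h$ from a factor of genus $h$, then the general curve in this factor is a {\it chain} of smooth curves of positive genus joining the two marked points. For otherwise the path between the marked points has genus less than $h$, and $\theta^h$ vanishes on the stratum.
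\end{enumerate}

For $j\geq 2$, set
\[
T_{i,j}:=\lambda_{i-1}\psi_1\psi_2A^{j-2}\quad\text{on }\Mct_{i,2}.
\]
The class $\lambda_iT_{i,j}$ vanishes on the whole boundary, because $\lambda_i\lambda_{i-1}$ vanishes on all boundary divisors except that of rational tails, where $\psi_1=0$. The next two statements are proven in \S\ref{pos}.

\begin{lem}
\label{P1}
If $X\subset\M_{g,2}$ has surplus $J\geq 2$, then $\pair{\Xb\cdot\theta^gA^{J-1}}>0$.
\end{lem}

\begin{lem}
\label{P2}
Let $Z\subset\Delta_i$ be a subvariety whose general curve has smooth left half, and let $j\geq 2$. If $\pair{Z\cdot(A^{i+j-1}\otimes\theta^{g-i}\psi_2^e)}>0$, then $\pair{Z\cdot(T_{i,j}\otimes\theta^{g-i}\psi_2^e)}>0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{top}(ii)]
Let $V\subset\Xb$ satisfy $\pair{V\cdot\theta^gA^e}>0$ with $e\geq 1$. By (c), its general curve is a chain. By (b), we may replace one factor $A$ by the sum of the cotangent classes of all components of the chain. Applying (\ref{rel}) to each component, we find a divisor $V'\subset V$ parametrizing longer chains, with $\pair{V'\cdot\theta^gA^{e-1}}>0$.

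Starting from Lemma \ref{P1}, we reach a family $V$ of chains of length at least $J$ with $\pair{V\cdot\theta^g}>0$. So $x_1-x_2$ is zero in the Jacobian at some point of $V$. This point is a flag curve, and each of the links of the chain contributes at least one tail.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top}(iii)]
For $2\leq j\leq J-1$, define
\[
I(i,j):=\pair{\Xb\cdot\delta_i\cdot(T_{i,j}\otimes\theta^{g-i}\psi_2^{J-j-1})}.
\]
The cycle $\Xb\cdot\delta_i$ is effective, and each of its components contributes a non-negative amount.

\vskip 4pt
{\it Step 1. For every $j$, some $I(i,j)$ is positive.} By Lemma \ref{P1}, (b) and (\ref{rel}), some component $Z$ of some $\Xb\cap\Delta_l$ satisfies
\[
\pair{Z\cdot\theta^g\psi_1^{j-1}\psi_2^{J-j-1}}>0.
\]
Its general curve is a chain; let $i$ be the genus of the first component. Then $Z$ is also a component of $\Xb\cap\Delta_i$, and $\theta^g$ restricts to a positive multiple of $\theta^i\otimes\theta^{g-i}$. By (b) and Lemma \ref{P2}, we get $I(i,j)>0$.

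Let $i(j)$ be the largest $i$ with $I(i,j)>0$.

\vskip 4pt
{\it Step 2. We have $i(j+1)>i(j)$.} Let $2\leq j\leq J-2$, fix any $i$, and put $\mu=T_{i,j}\otimes\theta^{g-i}\psi_2^{J-j-2}$. For $l>i$ write $\Xb\cdot\delta_l=\sum m_ZZ$. Then $\pair{\Xb\cdot\delta_l\cdot\delta_i\cdot\mu}=G_l^+-G_l^-$, where
\[
G_l^+=\sum_{Z\not\subset\Delta_i}m_Z\pair{Z\cdot\delta_i\cdot\mu},\qquad
G_l^-=\sum_{Z\subset\Delta_i}m_Z\pair{Z\cdot(\psi_2\otimes 1+1\otimes\psi_1)\cdot\mu}.
\]
All summands are non-negative. On the other hand, we may intersect with $\delta_i$ first and apply (\ref{rel}) to the right half. This gives
\begin{equation}
\label{twoways}
\sum_{l>i}(G_l^+-G_l^-)=\pair{\Xb\cdot\delta_i\cdot\mu\cdot(1\otimes(\psi_1+\psi_2))}\geq I(i,j)\geq 0.
\end{equation}
We claim that
\begin{equation}
\label{claim}
G_l^+>0\ \text{ for some } l>i\quad\Longrightarrow\quad i(j+1)>i.
\end{equation}
Take $Z\not\subset\Delta_i$ and a component $V$ of $Z\cap\Delta_i$ with $\pair{V\cdot\mu}>0$. The general curve of $V$ is a chain whose first component has genus $i$. The general curve of $Z$ is a partial smoothing of it in which the first node is smoothed. It is therefore a chain whose first component has genus $i'$ with $i<i'\leq l$, and $Z$ is a component of $\Xb\cap\Delta_{i'}$.

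On $V$, the class $\theta^{g-i}$ is a positive multiple of $\theta^{i'-i}\otimes\theta^{g-i'}$. Viewing $V$ inside $\Delta_{i'}$, we get from (b) that
\[
\pair{V\cdot(A^{i'+j-1}\otimes\theta^{g-i'}\psi_2^{J-j-2})}>0.
\]
Now $V$ is a component of the intersection of $Z$ with a divisor pulled back from the left factor of $\Delta_{i'}$. Hence $\pair{Z\cdot(A^{i'+j}\otimes\theta^{g-i'}\psi_2^{J-j-2})}>0$, and Lemma \ref{P2} gives $I(i',j+1)>0$. This proves (\ref{claim}). Taking $i=i(j)$ in (\ref{twoways}) completes the step.

\vskip 4pt
{\it Step 3. Both halves are smooth.} Let $3\leq j\leq J-1$ and $i=i(j)$, and let $Z$ contribute positively to $I(i,j)$. Its general curve has a smooth left half, and its right half is a chain. Apply Step 2 to the pair $(i,j-1)$. By (\ref{claim}), all $G_l^+$ vanish. By (\ref{twoways}), so do all $G_l^-$.

If $Z$ were contained in $\Delta_l$ for some $l>i$, it would contribute to $G_l^-$ the term
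\[
\pair{Z\cdot(T_{i,j-1}\psi_2\otimes\theta^{g-i}\psi_2^{J-j-1})},
\]
which is positive by (b). Hence the right half is smooth.

Put $m(j)=i(j)-j$. The classes paired with $Z$ on the two factors, including the top Hodge classes, have degrees $2i+j-1$ and $2(g-i)+J-j-1$. These are lower bounds for the dimensions of the two projections. So $Z$ is a splitting of type
\[
\bigl(m(j),\,j;\ c-m(j),\,J-j\bigr).
\]
In particular $0\leq m(j)\leq c$. By Step 2, the function $m$ is non-decreasing.

\vskip 4pt
{\it Step 4. The choice of $j$.} Let $q=\lfloor J/3\rfloor\geq 2$. If $m(3)=0$ or $m(J-3)=c$, then one half of the corresponding splitting has genus $3$ and dominates $\M_{3,2}$. Lemma \ref{three} below gives, up to exchanging the two halves, a splitting of type $(c-1,J-2;1,2)$. It satisfies the required inequality.

Assume then that $m(3)\geq 1$ and $m(J-3)\leq c-1$. If $m(3e)=e$ for some $1\leq e\leq q-1$, take $j=3e$. The two values of $u$ are $e$ and $\min\{c-e,q-e\}$, with sum $u(c,J)$.

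If there is no such $e$, then $m(3e)-e$ stays positive, since it starts non-negative and drops by at most one at each step. Thus $m(J-3)\geq m(3q-3)\geq q$. Taking $j=J-3$, the two values of $u$ are $q-1$ and $1$.
\end{proof}

The last step relied on the following result, which moves one condition across a node.

\begin{lem}
\label{three}
Let $X\subset\M_{g,2}$ have codimension $c\geq 1$, with $g\geq 5$. If $\Xb\cap(\M_{g-3,2}\times\M_{3,2})$ dominates $\M_{3,2}$, then it has a component whose projections have codimension at most $c-1$ and at most $1$.
\end{lem}

\begin{proof}
Suppose not. All components have codimension $c$. Hence, away from a closed subset $\Sigma\subset\M_{3,2}$ of codimension at least two, the intersection is a non-empty union of products $X_1\times\M_{3,2}$. Denote the two halves by $(Y,x_1,p)$ and $(D,q,x_2)$.

Near a general point of one such $X_1$, choose a chart $U=U_0\times\{|p|<1\}$. Here $U_0$ is a Kuranishi space of $(Y,x_1)$, and $p$ is the value of a local coordinate $\zeta$ on the curves. Put $z=\zeta-p$. Fix a submersive retraction $U\to X_1$ and a holomorphic function $F$ on $U$ vanishing on $X_1$.

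Let $w$ be a holomorphic family of local coordinates at $q$, defined near a point $v\in\M_{3,2}\setminus\Sigma$. The plumbing $zw=t$ gives a chart of $\Mct_{g,2}$ with coordinates $(y,v,t)$, where $y\in U$. In this chart, $\Xb$ is locally a finite cover of the product of $X_1$ with the space of pairs $(v,t)$. The mean value of $F$ on its sheets is a holomorphic function
\[
b[w]=b_1[w]\,t+b_2[w]\,t^2+\cdots.
\]

We examine how it depends on $w$. Scaling $w$ by $a$ multiplies $b_e$ by $a^{-e}$. Now let $\tilde w=w+aw^{e+1}+O(w^{e+2})$. The equation $z\tilde w=t$ can be written as $\tilde zw=t$, with
\[
\tilde z=z+at^ez^{1-e}+O(t^{e+1}).
\]
So, modulo $t^{e+1}$, the two charts differ by $y\mapsto y+at^e\xi_e$, where $\xi_e\in H^1(T_Y(-x_1-p))$ is, up to sign, the class of $z^{1-e}\partial_z$. Near a general point the sheets are convergent Puiseux series in $t$, on which $F$ and its derivatives along $X_1\times\M_{3,2}$ tend to zero with $t$. It follows that
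\begin{equation}
\label{change}
b[\tilde w]\equiv b[w]+a\,\xi_e(F)\,t^e\pmod{t^{e+1}}.
\end{equation}

If $\xi_1=\pm\partial_p$ is not tangent to $X_1$, choose $F$ and a point of $X_1$ with $\xi_1(F)\neq 0$. By (\ref{change}), $S:=b_1$ transforms as a non-zero multiple of an affine connection at $q$.

If $\xi_1$ is tangent to $X_1$, then $X_1$ is the preimage of a proper subvariety of $U_0$. Take the retraction and $F$ to come from $U_0$, with $dF\neq 0$. Up to a non-zero constant, $\xi_2(F)$ is the value at $p$ of the quadratic differential $dF$, so we may assume that it is non-zero. In this case $b_1\,dw$ is a $1$-form in the variable $q$, and so is $\partial_pb_1\,dw$. Write the latter near $q$ as $(\beta+\beta'w+\cdots)\,dw$.

For $\tilde w=w/(1-aw)$, the equation $z\tilde w=t$ is exactly $(z+at)w=t$. Hence $b[\tilde w](p)=b[w](p-at)$, and
\[
b_2[\tilde w]=b_2[w]-a\beta,\qquad\beta'[\tilde w]=\beta'[w]-2a\beta.
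\]
Thus $S:=b_2-\beta'/2$ is invariant under these substitutions. By (\ref{change}) with $e=2$, it transforms as a non-zero multiple of a projective connection at $q$.

In both cases, with the point of $X_1$ fixed, $S$ extends over $\Sigma$ by Hartogs' theorem. We claim that it does not depend on $x_2$. Fix a non-hyperelliptic curve $D$. The differential of $S$ with respect to $x_2$ is a section of $K_D^e\boxtimes K_D$ on $D\times D$ minus the diagonal, with $e=1$ or $2$. The diagonal has negative self-intersection, so it has a strongly pseudoconvex neighbourhood. The sections on the punctured neighbourhood, modulo those that extend, form a finite-dimensional space (see \cite{La}). Our section is therefore meromorphic. A pole of order $m$ along the diagonal yields a non-zero section of $K_D^{e+1-m}$, so $m\leq 3$. For fixed $q$, the function $S$ of $x_2$ thus has at most a double pole at $q$ and no other pole. Hence it is constant.

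In the first case we obtain a holomorphic affine connection on $D$, which is impossible as $\deg K_D\neq 0$. In the second we obtain a holomorphic family of projective connections over $\M_3$. This is also impossible (compare \cite{ZT}). Under a change of homology basis, the Bergman projective connection changes by a constant multiple of $d\log\det(\mathsf{C}\Omega+\mathsf{D})$, where $\Omega$ is the period matrix and quadratic differentials are viewed as $1$-forms on $\M_3$ \cite{Fay}. The difference of the two projective connections would therefore define a holomorphic connection on the determinant of the Hodge bundle. But $\M_3$ contains complete curves, on which this line bundle has positive degree.
\end{proof}

\section{Monodromy and positivity}
\label{pos}

\begin{proof}[Proof of Theorem \ref{top}(i)]
The image of $X$ in $\M_g$ has codimension at most $g-2$. Work at a very general point $C$ of this image, with conormal space $N\subset H^0(K^2)$, and put $H=H^1(C,\mathbb{C})$. The Lie algebra $\mathfrak{g}$ of the algebraic monodromy group is a Hodge substructure of $\mathfrak{sp}(H)$, and the derivative of the period map takes values in $\mathfrak{p}=\mathfrak{g}^{-1,1}$ \cite{An}. Let $\mathfrak{s}$ be the Lie algebra generated by $\mathfrak{p}$, its conjugate, and the Hodge grading element.

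Suppose that $V\subset H$ is a proper non-zero $\mathfrak{s}$-submodule. After conjugating, we may assume $\dim V^{1,0}\geq\dim V^{0,1}$. Then $V^{1,0}$ and $(V^\perp)^{1,0}$ are non-zero subspaces of $H^0(K)$ whose dimensions add up to at least $g$. Their product lies in $N$, because $\mathfrak{p}$ preserves $V$. By Hopf's lemma it has dimension at least $g-1$, a contradiction.

So $H$ is irreducible and $\mathfrak{s}$ is semisimple. The grading is non-trivial on each simple factor and has only two eigenvalues on $H$, so $\mathfrak{s}$ is simple. By Satake's list \cite[1.3.9]{De}, the symplectic representation $H$ is either the standard representation of $\mathfrak{sp}_{2g}$, a middle exterior power for $\mathfrak{sl}_{m+1}$, or a spin representation of $\mathfrak{so}_{m+2}$. In the last two cases $\dim\mathfrak{p}=m$, and $m<2g-1$ unless $\mathfrak{s}=\mathfrak{sp}_{2g}$. By the Torelli theorem, $\dim\mathfrak{p}\geq 2g-1$. Hence $\mathfrak{s}$ equals $\mathfrak{sp}_{2g}$, and so does its ideal generated by $\mathfrak{p}$ and $\overline{\mathfrak{p}}$, which lies in $\mathfrak{g}$.
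\end{proof}

We prove Lemmas \ref{P1} and \ref{P2} with differential forms. For a Hodge bundle $\mathbb{E}$ of rank $g$, Mumford's relation $c(\mathbb{E})c(\mathbb{E}^\vee)=1$ shows that $\lambda_k$ is the push-forward of $\eta^{g-1+k}$, where $\eta$ is the nef tautological class on $\mathbb{P}(\mathbb{E})$. The Hodge metric represents $\eta$ by a semipositive form. At the point determined by $\omega\in H^0(K)$, this form is positive on the fibre, and its kernel projects isomorphically onto the annihilator of $\omega H^0(K)$.

The class $\theta$ is represented by the semipositive {\it Betti form}. Its kernel consists of the directions in which the real torus coordinates of $x_1-x_2$ are constant. This is the annihilator of $\phi H^0(K)\subset H^0(K^2(x_1+x_2))$, where $\phi$ is the differential of the third kind with residues $\pm 1$ and imaginary periods. The class $A$ is represented by a Fubini-Study form.

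The next lemma is a variant of the integration formula for nef adelic line bundles in \cite{YZ}.

\begin{lem}
\label{CW}
If $\mu$ is a monomial in classes $A,\theta,\lambda_k$, then $\pair{V\cdot\mu}$ is the integral over $V$ of the form representing $\lambda_g\,\mu$.
\end{lem}

\begin{proof}
Pass to a finite cover and to a fibre product of projectivized Hodge bundles. We then have to compare $\int_U\alpha_1\wedge\cdots\wedge\alpha_m$, where $U$ is smooth and quasi-projective and $\alpha_i$ is the curvature of a weight $\chi_i$ on a line bundle $L_i$, with an intersection number. Shrinking $U$, assume that it is the complement of the zero locus of a section $s$ of a very ample bundle $B$ on a compactification. Let $\chi_B$ be a Fubini-Study weight.

For each rational $\varepsilon>0$, the class $L_i+\varepsilon B$ extends to a class $L_{i,\varepsilon}$ on a smooth compactification, with a smooth semipositive weight $\chi_{i,\varepsilon}$ satisfying
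\[
|\chi_i+\varepsilon\chi_B-\chi_{i,\varepsilon}|\leq\varepsilon(\chi_B-\log|s|)+O(1).
\]
For $\eta$ this follows from nefness and the logarithmic growth of the Hodge norm \cite{Sch}. For $\theta$ one uses the semiample classes in (a) with $N$ a large power of $2$, and the estimate is Tate's telescoping argument \cite[\S 6.1]{YZ}. These extensions agree with $\theta+\varepsilon B$ over the compact type locus. So $\prod L_{i,\varepsilon}$ tends to $\pair{V\cdot\mu}$, up to the degree of the cover.

On $L_{i,\varepsilon}+2\varepsilon B$ we now have three plurisubharmonic weights which, up to constants, satisfy
\[
\chi_{i,\varepsilon}+2\varepsilon\log|s|\ \leq\ \chi_i+2\varepsilon\chi_B+\varepsilon\log|s|\ \leq\ \chi_{i,\varepsilon}+2\varepsilon\chi_B.
\]
Mixed non-pluripolar masses increase with the weights \cite[Theorem 1.1]{DDL}. Hence
\[
\prod L_{i,\varepsilon}\leq\int_U\bigwedge(\alpha_i+2\varepsilon\,dd^c\chi_B)\leq\prod(L_{i,\varepsilon}+2\varepsilon B).
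\]
Let $\varepsilon$ tend to zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{P1}]
Let $N$ be the conormal space of $X$ at a smooth point. By Lemma \ref{CW}, it suffices to find a point and a differential $\omega\neq 0$ for which the sum
\begin{equation}
\label{direct}
N+\omega H^0(K)+\phi H^0(K)
\end{equation}
is direct.

First allow $\phi$ to be any differential of the third kind with residues $\pm 1$. At a general point of $X$, the points $x_1,x_2$ are not conjugate under a hyperelliptic involution, since this condition has codimension $g-1$. So $|K+x_1+x_2|$ is birational. Let $G$ be a general effective divisor of degree $g-2$. No non-zero element of $N$ vanishes on $G$, and $|K+x_1+x_2-G|$ has no base points. Choose $\omega$ and $\phi$ spanning a base point free pencil in this series. The relations between $\omega H^0(K)$ and $\phi H^0(K)$ are given by $H^0(G-x_1-x_2)=0$, and both spaces vanish on $G$. So (\ref{direct}) is direct.

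The existence of such an $\omega$ is a Zariski open condition on the affine bundle of all $\phi$ over $X$. It remains to show that the differentials with imaginary periods are Zariski dense in this bundle. We use a complexification argument in the manner of \cite{ACZ}.

Let $\mathbb{A}\subset H^1(C\setminus\{x_1,x_2\},\mathbb{C})$ be the affine space of classes with period $1$ around $x_1$. The algebraic monodromy group of $\mathbb{A}$ lies in $\mathrm{Sp}(H)\ltimes H$ and surjects onto $\mathrm{Sp}(H)$. If it did not contain $H$, it would be reductive and would fix a rational point of $\mathbb{A}$. By the theorem of the fixed part \cite{An}, the section $x_1-x_2$ would then be torsion. But the torsion loci have dimension $2g-1<\dim X$. So the group contains all translations.

For $y$ in the universal cover of the smooth locus of $X$, let $P(y)\subset\mathbb{A}$ consist of the classes of $\phi/2\pi\sqrt{-1}$. The point $P(y)\cap\overline{P(y')}$ is holomorphic in $y$ and antiholomorphic in $y'$. For $y'=y$, it gives the differential with imaginary periods. An algebraic function vanishing on these differentials therefore vanishes at $P(y)\cap\overline{P(y')}$ for all $y'$. In particular it vanishes at $P(y)\cap\gamma\overline{P(y)}$ for all $\gamma$ in the monodromy group, hence for all translations $\gamma$. These points fill $P(y)$.
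\end{proof}

\begin{proof}[Proof of Lemma \ref{P2}]
By (c), the right half is a chain. By (b), we may replace $\psi_2$ on the right by an ample class from the last component of the chain, and $T_{i,j}$ by $\lambda_{i-1}A^j$. Work on the projectivized Hodge bundle of the right half. At each point, the product of the forms coming from the right half is a sum of terms $\bigwedge_k\sqrt{-1}\,\ell_k\wedge\bar\ell_k$, for linear forms $\ell_k$.

By the hypothesis and Lemma \ref{CW}, on a non-empty open set the common kernel of the $\ell_k$ in one such term maps isomorphically onto a subspace $R$ of the tangent space of $\M_{i,2}$, of dimension $2i+j-1$. Take a point of this open set which is general in $Z$, and let $Y$ be its left half. The annihilator $N$ of $R$ in $H^0(K_Y^2)$ has dimension at most $i-j\leq i-2$.

It suffices to show that the form representing $\lambda_i\lambda_{i-1}$ is non-zero on $R$. This holds if there are $\omega,\omega'$ such that $\omega H^0(K_Y)+\omega'H^0(K_Y)$ has dimension $2i-1$ and meets $N$ trivially.

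If $Y$ is not hyperelliptic, take a basis of the base point free pencil $H^0(K_Y-G)$, where $G$ is general effective of degree $i-2$. If $Y$ is hyperelliptic, then the image of $Z$ in $\M_i$ lies in the hyperelliptic locus, which has codimension $i-2$. So $N$ is the anti-invariant part of $H^0(K_Y^2)$. Any $\omega,\omega'$ without common zeros then generate the invariant part, of dimension $2i-1$.
\end{proof}

\section{Components of the expected dimension}
\label{appl}

For $r\geq 5$, Theorem \ref{main} locates the point at which superabundance begins.

\begin{cor}
Let $r\geq 5$ and $2r\leq d\leq g-1$. The variety $\W^r_{g,d}$ is pure of dimension $3g-3+\rho$ if $-\rho<g-d+2r-2$, and has a superabundant component if $-\rho>g-d+2r-2$. In the case of equality, it is pure of dimension $3g-3+\rho$ provided that $r\geq 19$.
\end{cor}

\begin{proof}
The number $(g-d+2r-2)+\rho$ is the difference between $3g-3+\rho$ and $2g-1+d-2r$. If it is negative, the hyperelliptic locus lies in a superabundant component. If it is at least $\epsilon$, a superabundant component would violate Theorem \ref{main}.
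\end{proof}

The inequality (\ref{small}) also gives a criterion valid for every $r$.

\begin{cor}
\label{harris}
Let $0<2r\leq d\leq g-1$. Let $\W$ be a component of $\W^r_{g,d}$ whose image in $\M_g$ has codimension $c$ and whose general fibre has dimension $f$. If $4c-3f\leq g$, then $\dim\W=3g-3+\rho$ and $c=\max\{0,-\rho\}$.
\end{cor}

\begin{proof}
In the notation of \S\ref{bound}, the hypothesis reads $3t\leq J$. If $J\leq 1$, then $f\geq c\geq g-1$, contrary to Martens' bound. So $J\geq 2$ and $t\leq u(c,J)$. Combining (\ref{small}) with $nn'\geq g+t$ gives $nn'=g+t$ and $c=t_+$. Thus $t=-\rho$.
\end{proof}

Consider a component of the Hilbert scheme of smooth non-degenerate curves in $\mathbb{P}^r$ whose image in $\M_g$ has codimension at most $g/4$. Let $L$ be the hyperplane bundle of its general member. By Corollary \ref{harris} and Serre duality, the pairs $(C,L)$ depend on at most $4g-3-h^0(L)h^1(L)$ parameters (this is immediate if $h^1(L)\leq 1$). Adding the choice of an $(r+1)$-dimensional subspace of $H^0(L)$ gives at most $3g-3+\rho$ parameters. So the component has the expected dimension, as Harris predicted in a range linear in $g$. We do not claim that the constant $1/4$ is optimal. The examples in \cite{BF} show that it cannot exceed $1/2$.

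\end{document}
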